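\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{const}[defi]{Construction}
\newtheorem{rmk}[defi]{Remark}
\newtheorem*{conv}{Convention}
\newtheorem*{plan}{Organization of the paper}
\theoremstyle{plain}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lmm}[defi]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ZZ}{\mathbb{Z}}
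\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\LBin}{\mathrm{LBin}}
\newcommand{\DBin}{\mathrm{DBin}}

\title{Embedding calculus in codimension one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the limit of the Goodwillie--Weiss tower for embeddings of a closed manifold $M$ in a closed simply connected manifold $N$ of dimension $n\geq 5$. In any codimension, a point of this limit determines a Poincar\'e embedding as soon as $H^{n-1}(N,M)$ vanishes. We deduce that a closed manifold of dimension $d\geq 4$ with $H_1=0$ embeds in $\RR^{d+1}$, after a connected sum with a homotopy sphere in $bP_{d+1}$, whenever the limit of its tower is non-empty. We also show that the limit distinguishes the isotopy classes of simply connected hypersurfaces up to $bP_{d+2}$.
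\end{abstract}

\tableofcontents

\section*{Introduction}

This paper shows that embedding calculus solves the existence and isotopy problems for a large class of submanifolds of codimension one and two. Let $M$ and $N$ be closed smooth manifolds of dimensions $d<n$. Let $\cJ$ be the poset of open subsets of $M$ which are diffeomorphic to a finite disjoint union of copies of $\RR^d$. The Taylor tower of Weiss and Goodwillie--Weiss \cite{Weiss99,GW} approximates an embedding by its restrictions to such subsets, and its limit is the target of the map
\begin{equation}\label{eta}
\eta:\Emb(M,N)\longrightarrow T_\infty\Emb(M,N):=\holim_{V\in\cJ}\,\Emb(V,N).
\end{equation}
We call a point of this limit a \emph{$T_\infty$-embedding}. It has an underlying map $f:M\to N$, well defined up to homotopy.

For $n-d\geq 3$, the map $\eta$ is a weak equivalence by the theorem of Goodwillie, Klein and Weiss \cite{GW,GK}, of which a shorter proof is outlined in \cite{Short}. In that range, a $T_\infty$-embedding guarantees the existence of an embedding, and two embeddings are isotopic when the limit does not separate them.

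For $n-d\leq 2$, the connectivity estimates behind this theorem stop improving along the tower, and it is an open problem to determine what the limit sees. Krannich and Kupers \cite{KrK} prove convergence when $n\leq 2$. For classical knots, the tower is related to finite type invariants \cite{Volic,Kos}. In codimension zero, Knudsen and Kupers \cite{KnK} show that convergence fails in dimension $4$ and that some exotic spheres have no $T_\infty$-embedding in the standard sphere. Krannich, Kupers and Mezher \cite{KKM} determine which exotic spheres of dimension $\not\equiv 1 \pmod 4$ are detected at the finite stages. To our knowledge, no earlier result in ambient dimension at least $5$ turns a $T_\infty$-embedding of a closed manifold of codimension one or two into an embedding.

For simply connected targets, we replace the assumption $n-d\geq 3$ by the condition
\begin{equation}\tag{H}\label{H}
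f^*:H^{n-2}(N)\longrightarrow H^{n-2}(M)\quad\text{is surjective.}
\end{equation}
When $f$ is an embedding, (\ref{H}) says that $H_1(N\setminus f(M))=0$. It is automatic for $n-d\geq 3$. It holds in codimension one whenever $H_1(M)=0$. For $M$ connected and oriented of codimension two, it means that the class $f_*[M]$ is primitive. As in \cite{KM}, we write $bP_{m+1}$ for the finite group of homotopy $m$-spheres bounding parallelizable manifolds, which is trivial for even $m$.

\begin{thmA}[Theorem \ref{exist} and Corollary \ref{euclid}]
Let $N$ be simply connected of dimension $n\geq 5$, and consider a $T_\infty$-embedding of $M$ in $N$ whose underlying map $f$ satisfies (\ref{H}). If $n-d\geq 2$, then $f$ is homotopic to an embedding. If $n-d=1$, this is true after replacing each component of $M$ by its connected sum with an element of $bP_{d+1}$. In particular, if $d\geq 4$ is even and $H_1(M)=0$, then
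$$
M\text{ embeds in }\RR^{d+1}\quad\Longleftrightarrow\quad T_\infty\Emb(M,\RR^{d+1})\neq\emptyset .
$$
\end{thmA}

\begin{thmB}[Theorem \ref{unique} and Corollary \ref{inj}]
Let $N$ be simply connected of dimension $n\geq 5$. Let $e_0,e_1:M\to N$ be embeddings whose complements have simply connected components, and assume that $\eta(e_0)$ and $\eta(e_1)$ are joined by a path. If $n-d\geq 2$, then $e_0$ and $e_1$ are isotopic. If $n-d=1$, they are isotopic up to a diffeomorphism of $M$ which is supported in discs and represents elements of $bP_{d+2}$. In particular, if $M$ is simply connected and $d=n-1$ is odd, then $\eta$ is injective on path components.
\end{thmB}

We do not claim that $\eta$ is surjective on path components, nor that the groups $bP$ cannot be removed from these statements. The proofs use no disjunction theorem. They consist of two homotopy theoretic steps, described below, followed by surgery.

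\subsubsection*{First step: The collapse map}

A $T_\infty$-embedding $x$ has a normal bundle $E\to M$, with disc bundle $D$ and sphere bundle $S$. Although $x$ has no image in $N$, it embeds the part of $D$ lying over any finite union of discs $K\subset M$, up to a contractible choice. We denote by $X_K$ the complement of this part. Collapsing $X_K$ and passing to the limit over $K$ gives a map of Thom spectra $\kappa_x$.

\begin{thmC}[Theorem \ref{collapse}]
The map $\kappa_x:N^{-TN}\to M^{-TM}$ is Atiyah dual to $f$, naturally in $x$. In particular, it sends the Pontryagin--Thom class of $N$ to that of $M$.
\end{thmC}

Stable collapse maps and Atiyah duality were introduced into embedding calculus in \cite[Section 4]{KKM}. We need a version that is compatible with the spaces $X_K$, and we prove it directly.

\subsubsection*{Second step: The complement}

We define the complement of $x$ by
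$$
X:=\holim_K X_K .
$$
One may think of $X$ as the space of positions of one extra point, in the multivariable calculus of Munson and Voli\'c \cite{MV} for the pair formed by $M$ and this point. For a genuine submanifold of codimension at least three, Tillmann and Weiss \cite{TW} prove that such a limit recovers the complement, and Weiss \cite{Weiss15} applies this kind of formula to configuration categories. These arguments rest on connectivity estimates, which are not available here.

Instead, we pass to cochains. The colimit of the complexes $C^*(X_K)$ is computed by Poincar\'e duality in every codimension. Since the colimit is essentially sifted, it is also a colimit of derived binomial rings. Condition (\ref{H}) then allows us to realize it by a space, using the integral homotopy theory of Kubrak, Shuklin and Zakharov \cite{KSZ} (see also \cite{Ekedahl,Horel,Antieau}).

\begin{thmD}[Theorem \ref{compl}]
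Let $N$ be simply connected and let $x$ satisfy (\ref{H}). Then $X$ has finitely many components, each equivalent to a simply connected finite complex, and there is a weak equivalence
$$
X\cup_S D\longrightarrow N .
$$
\end{thmD}

In codimension one, this is a Jordan--Brouwer separation theorem for $T_\infty$-embeddings. Theorem D provides a Poincar\'e embedding and Theorem C says that its normal invariant is trivial. The method of Browder \cite{Br66} and Wall \cite[Chapter 11]{Wall} then produces smooth embeddings.

\begin{plan}
Section \ref{S1} collects what we need about normal bundles, Atiyah duality and derived binomial rings. In Section \ref{S2} we construct the spaces $X_K$ and prove \textbf{Theorem C}. Section \ref{S3} contains the proof of \textbf{Theorem D}. In Section \ref{S4} we carry out the surgery and prove \textbf{Theorems A} and \textbf{B}. The special cases stated above are derived in Section \ref{S5}.
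\end{plan}

\begin{conv}
Manifolds and embeddings are smooth, and (co)homology has integer coefficients unless stated otherwise. Limits, colimits and pushouts are taken in the homotopical sense. In Sections \ref{S1} to \ref{S4}, $N$ is a closed, oriented, simply connected manifold of dimension $n\geq 5$, and $M$ is a non-empty closed manifold of dimension $1\leq d<n$, possibly disconnected. We set $q=n-d$.

We often use the following form of the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lurie}. A space is the homotopy colimit of a diagram of open subsets indexed by a poset if, for every point, the indices whose subset contains this point form a weakly contractible poset. In our applications the latter posets are always codirected.
\end{conv}

\section{Background and conventions}\label{S1}

We first equip $T_\infty$-embeddings with tubular neighbourhoods. We then recall the two outside tools used in Sections \ref{S2} and \ref{S3}.

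\subsection{Normal bundles}

\begin{defi}\textbf{Thick $T_\infty$-embeddings}

\noindent Let $E$ be a Euclidean vector bundle of rank $q$ over $M$. We use the same letter for its total space, an $n$-manifold, and we write $D$ and $S$ for its unit disc and sphere bundles. The parts of $E$ and $D$ over a subset $A\subset M$ are denoted by $E_A$ and $D_A$. We set
$$
\cT(E):=\holim_{V\in\cJ}\,\Emb(E_V,N).
$$
\end{defi}

\begin{lmm}\label{thick}
Every $T_\infty$-embedding lifts to $\cT(E)$ for some $E$. For every $E$, restriction to the zero section gives a cartesian square
$$
\xymatrix@R=15pt{
\Emb(E,N)\ar[r]\ar[d] & \cT(E)\ar[d]\\
\Emb(M,N)\ar[r]^-{\eta} & T_\infty\Emb(M,N).}
$$
\end{lmm}

\begin{proof}
Let $\mathrm{Iso}$ and $\mathrm{Mono}$ denote the spaces of fibrewise bijective and fibrewise injective bundle maps, covering arbitrary maps of the bases. The derivative along the zero section gives a square
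$$
\xymatrix@R=15pt{
\Emb(E_V,N)\ar[r]\ar[d] & \mathrm{Iso}(TV\oplus E_V,TN)\ar[d]\\
\Emb(V,N)\ar[r] & \mathrm{Mono}(TV,TN).}
$$
It is cartesian for $V\in\cJ$, because an embedding of a union of open discs is determined up to homotopy by its $1$-jets at the centres. It is cartesian for $V=M$ by the tubular neighbourhood theorem. Since $\hocolim_{\cJ}V\simeq M$, the limit over $\cJ$ of the right column is its value at $M$. Hence $\cT(E)$ is the pullback of $T_\infty\Emb(M,N)$ along $\mathrm{Iso}(TM\oplus E,TN)\to\mathrm{Mono}(TM,TN)$. The second claim follows by pasting. For the first one, take for $E$ the cokernel of the monomorphism $TM\to f^*TN$ determined by the $T_\infty$-embedding.
\end{proof}

\subsection{Atiyah duality}

Let $Q$ be a manifold without boundary. For a space $A$ over $Q$, let $A^{-T}$ be the Thom spectrum of the pullback of $-TQ$. For a map $A'\to A$, let $(A,A')^{-T}$ be the cofibre of $A'^{-T}\to A^{-T}$. We write $\Sph^C$ for the spectrum of maps from $C_+$ to the sphere spectrum $\Sph$, and $1\in\Omega^\infty\Sph^C$ for the unit.

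For $y\in Q$, the spectrum $(Q,Q\setminus y)^{-T}$ is identified with $\Sph$ by any chart $T_yQ\to Q$ centred at $y$ whose derivative is the identity. Such charts form a contractible space. Letting $y$ vary in a compact subset $C\subset Q$, we get a map
$$
\delta:(Q,Q\setminus C)^{-T}\longrightarrow\Sph^{C}.
$$
It has the following standard properties \cite{Atiyah,MS}.
\begin{itemize}
\item[(D1)] It is natural in $C$ and with respect to continuous families of open embeddings $Q\to Q'$.
\item[(D2)] It is an equivalence if $C$ is a compact submanifold, possibly with corners.
\item[(D3)] If $C$ is a closed manifold embedded in $Q$, the source of $\delta$ is $C^{-TC}$. There is a preferred path from $\delta[C]$ to $1$, where $[C]\in\Omega^\infty C^{-TC}$ is the Pontryagin--Thom class. If $Q$ is closed too, the collapse map $Q^{-T}\to C^{-TC}$ sends $[Q]$ and its path to $[C]$ and its path.
\end{itemize}
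To see the path in (D3), embed $Q$ in a large $\RR^k$. At a point $y$, the class $\delta[C]$ is the map collapsing $S^k$ onto a small ball around $y$, and rescaling deforms it to the identity. This deformation depends only on the germ of the embedding at $y$, which gives the last assertion.

\subsection{Derived binomial rings}

A complex is called connective (resp. coconnective) if its cohomology vanishes in positive (resp. negative) degrees. We use derived binomial rings only through the following results, which are stated in \cite[Section 1.3]{KSZ} and proved in that paper.

\begin{thm}[Kubrak--Shuklin--Zakharov]\label{ksz}
There is a monad $\LBin$ on the derived $\infty$-category $\mathcal D(\ZZ)$, preserving sifted colimits and connective objects, whose $\infty$-category of algebras $\DBin$ has the following properties.
\begin{itemize}
\item[$(i)$] It has all limits and colimits. The forgetful functor to $\mathcal D(\ZZ)$ preserves limits and sifted colimits. It factors through a functor to $E_\infty$-algebras over $\ZZ$ which preserves all colimits.
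\item[$(ii)$] For a space $A$, let $C^*(A)=\lim_A\ZZ\in\DBin$ be its singular cochains. The functor $C^*$ is adjoint to $\Spec(R)=\Map_{\DBin}(R,\ZZ)$. The unit $A\to\Spec C^*(A)$ is an equivalence if $A$ is simply connected of finite type.
\item[$(iii)$] An object $R$ is equivalent to the cochains of a simply connected space of finite type if and only if it is coconnective, each $H^i(R)$ is finitely generated, $H^0(R)=\ZZ$, $H^1(R)=0$ and $H^2(R)$ is torsion-free.
\end{itemize}
\end{thm}

\section{The collapse map of a $T_\infty$-embedding}\label{S2}

We fix a point $x\in\cT(E)$. In this section we build the partial complements $X_K$ and identify the resulting collapse map. Condition (\ref{H}) plays no role yet.

\subsection{The partial complements}

\begin{const}\label{XK}
Let $\cK$ be the poset of compact subsets of $M$ which are finite disjoint unions of smoothly embedded closed $d$-discs, the empty set included. For $K\in\cK$, let $\cJ_K\subset\cJ$ consist of those $V$ which contain $K$. Since $K$ has a basis of neighbourhoods in $\cJ$, this poset is codirected and its realization $|\cJ_K|$ is contractible.

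In the Bousfield--Kan model, $x$ is a collection of maps
$$
|\cJ_{\geq V}|\longrightarrow\Emb(E_V,N),\qquad t\longmapsto x^V_t,
$$
such that $x_t^{V'}$ restricts to $x^V_t$ for $V\subset V'$ and $t\in|\cJ_{\geq V'}|$. Their restrictions to $D_K$ glue to a continuous family of embeddings $x_t:D_K\to N$ indexed by $t\in|\cJ_K|$. We set
$$
\begin{array}{ll}
N_K=|\cJ_K|\times N, & X_K=\{(t,z)\in N_K\mid z\notin x_t(D_K)\},\\[4pt]
P_K=\displaystyle\hocolim_{V\in\cJ_K}E_V,\qquad & Y_K=\displaystyle\hocolim_{V\in\cJ_K}\,(E_V\setminus D_K).
\end{array}
$$
The space $P_K$ is glued from the products $|\cJ_{\geq V}|\times E_V$. The formula $(t,y)\mapsto(t,x_t^V(y))$ defines a map of pairs $(P_K,Y_K)\to(N_K,X_K)$, which is contravariantly natural in $K$. The derivatives of the $x^V_t$ identify the pullbacks of $TE$ and $TN$ to $P_K$.
\end{const}

\begin{lmm}\label{push}
One has the following properties.
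\begin{itemize}
\item[$(i)$] The projections $P_K\to E$, $Y_K\to E\setminus D_K$ and $N_K\to N$ are weak equivalences.
\item[$(ii)$] The space $X_K$ is equivalent to the complement of a finite subset of $N$. An inclusion $K\subset K'$ which is bijective on $\pi_0$ induces a weak equivalence $X_{K'}\to X_K$.
\item[$(iii)$] The square formed by $Y_K$, $P_K$, $X_K$ and $N_K$ is a pushout.
\end{itemize}
\end{lmm}

\begin{proof}
For every $p\in M$, the set $K\cup\{p\}$ has a basis of neighbourhoods in $\cJ$. So the first two claims in $(i)$ follow from the Seifert--van Kampen theorem, and the third is clear.

By isotopy extension \cite{Cerf61}, $X_K\to|\cJ_K|$ is a fibre bundle, so $X_K\simeq N\setminus x_t(D_K)$ for any $t$. Each component of $D_K$ is an $n$-disc with corners. Removing it is equivalent to removing one of its interior points, which proves $(ii)$.

For $(iii)$, choose $V\in\cJ_K$, let $t$ be the corresponding vertex, and consider the diagram
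$$
\xymatrix@R=15pt{
E_V\setminus D_K\ar[r]\ar[d] & Y_K\ar[r]\ar[d] & X_K\ar[d]\\
E_V\ar[r] & P_K\ar[r] & N_K.}
$$
By $(i)$, the left square is equivalent to the square of the open cover of $E$ by $E_V$ and $E\setminus D_K$. The outer rectangle is equivalent to the square of the open cover of $N$ by $x^V_t(E_V)$ and $N\setminus x_t(D_K)$. Both are pushouts, hence so is the right square.
\end{proof}

We thus have pushout squares of spaces, natural in $K\in\cK$,
\begin{equation}\label{sqK}
\vcenter{\xymatrix@R=15pt{
E\setminus D_K\ar[r]\ar[d] & X_K\ar[d]\\
E\ar[r]^{f} & N,}}
\end{equation}
together with an isomorphism $TE\cong f^*TN$. In particular $E$ is oriented. Here $f$ is the composite $E\simeq P_\emptyset\to N$, and its restriction to $M$ is the underlying map of $x$. All this applies equally to a family of points of $\cT(E)$, so it is natural in $x$.

\subsection{Identification of the collapse map}

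\begin{lmm}\label{linear}
The following maps are equivalences:
$$
(E,E\setminus D)^{-T}\longrightarrow\holim_{K\in\cK}\,(E,E\setminus D_K)^{-T},\qquad
\colim_{K\in\cK}C^*(E\setminus D_K)\longrightarrow C^*(E\setminus D).
$$
\end{lmm}

\begin{proof}
The Seifert--van Kampen theorem, applied to the interiors of the sets $K$, gives $\hocolim_K D_K\simeq D$. By (D1) and (D2), the first map is $\Sph^D\to\holim_K\Sph^{D_K}$, so it is an equivalence. By (D2) and the Thom isomorphism, $C^*(E,E\setminus C)\simeq C_{n-*}(C)$ naturally for $C=D$ and $C=D_K$. Hence $\colim_K C^*(E,E\setminus D_K)\simeq C^*(E,E\setminus D)$. Since $\cK$ has an initial object, the colimit of the constant diagram $C^*(E)$ is $C^*(E)$, and the second claim follows.
\end{proof}

\begin{defi}\textbf{The collapse map $\kappa_x$}

\noindent Using the pushouts (\ref{sqK}) and Lemma \ref{linear}, we define
$$
\kappa_x:N^{-T}\longrightarrow\holim_K\,(N,X_K)^{-T}\simeq\holim_K\,(E,E\setminus D_K)^{-T}\simeq(E,E\setminus D)^{-T}\simeq M^{-TM}.
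$$
\end{defi}

\begin{thm}\label{collapse}
The square
$$
\xymatrix@R=15pt{
N^{-T}\ar[r]^{\kappa_x}\ar[d]_{\delta}^{\simeq} & M^{-TM}\ar[d]^{\delta}_{\simeq}\\
\Sph^N\ar[r]^{f^*} & \Sph^M}
$$
commutes up to a homotopy which is natural in $x$. If $x$ comes from an embedding $E\to N$, then $\kappa_x$ is its Pontryagin--Thom collapse and the homotopy is the one given by (D1). In all cases, $\kappa_x[N]=[M]$ in $\pi_0(M^{-TM})$.
\end{thm}

\begin{proof}
For $t\in|\cJ_K|$, we have the map
$$
(N,N\setminus x_t(D_K))^{-T}\xrightarrow{\ \delta\ }\Sph^{x_t(D_K)}\cong\Sph^{D_K}.
$$
The pair $(N_K,X_K)$ is a bundle pair over $|\cJ_K|$. So these maps assemble into a map $\delta_K:(N_K,X_K)^{-T}\to\Sph^{D_K}$, natural in $K$. Consider the diagram
$$
\xymatrix@R=18pt@C=18pt{
N_K^{-T}\ar[r]\ar[d]_{\mathrm{id}\wedge\delta} & (N_K,X_K)^{-T}\ar[d]^{\delta_K} & (P_K,Y_K)^{-T}\ar[l]_{\simeq}\ar[d]^{\simeq}\\
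|\cJ_K|_+\wedge\Sph^N\ar[r] & \Sph^{D_K} & (E,E\setminus D_K)^{-T}.\ar[l]_-{\delta}}
$$
The lower left arrow is restriction along the family $x_t:D_K\to N$. This family is the composite $|\cJ_K|\times D_K\subset P_K\to N$, so it represents the restriction of $f$ to $D_K$. The left square commutes by the naturality of $\delta$ in the compact subset. The right square commutes by (D1) for the families of open embeddings $x^V_t$. Both homotopies are natural in $K$ and in $x$. Taking the limit over $K$, and using $\holim_K\Sph^{D_K}\simeq\Sph^D\simeq\Sph^M$, we get the required homotopy.

If $x$ comes from an embedding $e:E\to N$, every $x^V_t$ is a restriction of $e$. The diagram is then the restriction to $D_K$ of the corresponding diagram for $e$ and $D$, which gives the second claim. The last claim follows from (D3), since $f^*(1)=1$.
\end{proof}

\section{The complement of a $T_\infty$-embedding}\label{S3}

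We keep the point $x\in\cT(E)$ and set $X=\holim_{K\in\cK}X_K$. The inclusions $E\setminus D\subset E\setminus D_K$ and the squares (\ref{sqK}) give a square
\begin{equation}\label{sq}
\vcenter{\xymatrix@R=15pt{
S\simeq E\setminus D\ar[r]\ar[d] & X\ar[d]\\
D\simeq E\ar[r]^-{f} & N,}}
\end{equation}
natural in $x$. The main result of this section is the following.

\begin{thm}\label{compl}
Assume that $f$ satisfies (\ref{H}). Then the square (\ref{sq}) is a pushout, the map $\pi_0S\to\pi_0X$ is surjective, and each component of $X$ is equivalent to a simply connected finite complex. If $q\geq 2$, then $X$ is connected. If $q=1$, then $E$ is trivial, and the graph with vertices $\pi_0X$ and edges $\pi_0M$ is a tree.
\end{thm}

The square (\ref{sq}) maps to all the squares (\ref{sqK}). So, once it is known to be a pushout, its collapse map $N^{-T}\to(N,X)^{-T}\simeq(D,S)^{-T}$ is $\kappa_x$.

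\subsection{Two lemmas on derived binomial rings}

The poset $\cK$ is not sifted, but it behaves as if it were for the diagrams that we consider.

\begin{lmm}\label{sifted}
Let $F:\cK\to\DBin$ be a functor which sends the inclusions that are bijective on $\pi_0$ to equivalences. Then the forgetful functor to $\mathcal D(\ZZ)$ preserves the colimit of $F$.
\end{lmm}

\begin{proof}
For $V\in\cJ$, set $F'(V)=\colim_{K\subset V}F(K)$. This colimit is filtered, so the forgetful functor preserves it. The sets $K$ having exactly one disc in each component of $V$ are cofinal, and $F(K)\to F'(V)$ is an equivalence for each of them. Hence $F'$ inverts the isotopy equivalences of $\cJ$.

The localization of $\cJ$ at the isotopy equivalences is the $\infty$-category $\mathcal{D}\mathrm{isk}_{/M}$, and this $\infty$-category is sifted \cite[Section 2.4]{AFT} (see also \cite[Appendix A]{Arakawa} and \cite[Section 5.5.2]{Lurie}). A localization is cofinal. So the forgetful functor preserves $\colim_{\cJ}F'$ by Theorem \ref{ksz}$(i)$.

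Finally, in both categories, $\colim_{\cJ}F'$ is the colimit of $F(K)$ over the poset of pairs $K\subset V$. The projection from this poset to $\cK$ is cofinal, because its comma poset under $K$ retracts by deformation onto the contractible poset $\cJ_K$. Thus $\colim_{\cJ}F'\simeq\colim_{\cK}F$ in both categories.
\end{proof}

In codimension one the complement is disconnected, so we need an extension of Theorem \ref{ksz}$(iii)$.

\begin{lmm}\label{real}
Let $R\in\DBin$ be coconnective, with finitely generated cohomology groups, $H^1(R)=0$ and $H^2(R)$ torsion-free. Let $\Omega\to I$ be a surjection of finite sets, and let $\varepsilon:R\to C^*(\Omega)=\ZZ^\Omega$ be a morphism which maps $H^0(R)$ isomorphically onto $\ZZ^I$. Then $\Spec R$ is a disjoint union, indexed by $I$, of simply connected spaces of finite type, and $R\to C^*(\Spec R)$ is an equivalence.
\end{lmm}

\begin{proof}
Let $R'\in\DBin$ be coconnective. By the monadic bar resolution, $\Map_{\DBin}(\ZZ^I,R')$ is the totalization of the cosimplicial space
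$$
[p]\longmapsto\Map_{\mathcal D(\ZZ)}(\LBin^p(\ZZ^I),R').
$$
Since $\LBin^p(\ZZ^I)$ is connective, the $p$-th term is the set $\mathrm{Hom}(H^0\LBin^p(\ZZ^I),H^0R')$. So the mapping space is discrete, and it is the equalizer of the first two cofaces.

The morphism $\varepsilon$ induces a levelwise injection of these cosimplicial sets. Therefore a morphism $\ZZ^I\to\ZZ^\Omega$ lifts to $R$ as soon as its image lies in $H^0(R)$. In particular, the inclusion $C^*(I)\to C^*(\Omega)$ lifts to a morphism $\ZZ^I\to R$, which is an isomorphism on $H^0$. Taking $R'=\ZZ$, we also see that $\Spec(\ZZ^I)$ is the set $I$ of evaluations, as these are the only ring homomorphisms $\ZZ^I\to\ZZ$.

For $i\in I$, let $R_i$ be the pushout of $R$ along the evaluation $\ZZ^I\to\ZZ$ at $i$. By Theorem \ref{ksz}$(i)$, its underlying complex is $R\otimes_{\ZZ^I}\ZZ$, the summand of $R$ cut out by the $i$-th idempotent. So $R\simeq\prod_iR_i$. By Theorem \ref{ksz}$(iii)$, $R_i\simeq C^*(A_i)$ with $A_i$ simply connected of finite type. Thus $R\simeq C^*(A)$ with $A=\coprod_iA_i$.

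The fibre of $\Spec R\to\Spec(\ZZ^I)=I$ over $i$ is $\Spec R_i$, which is $A_i$ by Theorem \ref{ksz}$(ii)$. So the unit $A\to\Spec C^*(A)$ is an equivalence, and the triangle identity of the adjunction gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{compl}}

Let $R=\colim_KC^*(X_K)$, the colimit being taken in $\DBin$. Each $X_K$ is simply connected of finite type by Lemma \ref{push}$(ii)$. Hence Theorem \ref{ksz}$(ii)$ gives
\begin{equation}\label{spec}
X\simeq\holim_K\,\Spec C^*(X_K)\simeq\Spec R .
\end{equation}

\subsubsection*{The cohomology of $R$ in positive degrees}

By Lemmas \ref{push}$(ii)$ and \ref{sifted}, the underlying complex of $R$ is the colimit of the complexes $C^*(X_K)$. The cochains on the pushouts (\ref{sqK}) form cartesian squares in $\mathcal D(\ZZ)$, and colimits preserve such squares in a stable category. By Lemma \ref{linear}, we obtain a cartesian square
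\begin{equation}\label{cart}
\vcenter{\xymatrix@R=15pt{
C^*(N)\ar[r]\ar[d] & R\ar[d]\\
C^*(D)\ar[r] & C^*(S).}}
\end{equation}
So $R$ is the cofibre of a map $C^*(D,S)\to C^*(N)$. By construction this map is induced by $\kappa_x$ through the Thom isomorphism. By Theorem \ref{collapse}, it is equivalent to $f_*:C_{n-*}(M)\to C_{n-*}(N)$. Writing $(N,M)$ for the pair defined by $f$, we get
\begin{equation}\label{HR}
H^i(R)\cong H_{n-i}(N,M).
\end{equation}
These groups are finitely generated, and they vanish for $i<0$.

Suppose for a moment that $q=1$. Reducing (\ref{cart}) modulo $2$, we see that $H^1(D,S;\ZZ/2)\to H^1(D;\ZZ/2)$ factors through $H^1(N;\ZZ/2)=0$. The image of the Thom class is $w_1(E)$. So $E$ is trivial, and $M$ is orientable because $TM\oplus E\cong f^*TN$.

Now let $q$ be arbitrary. Since $H^{n-1}(N)\cong H_1(N)=0$, condition (\ref{H}) says that $H^{n-1}(N,M)=0$. By universal coefficients, $H_{n-2}(N,M)$ is torsion-free and $H_{n-1}(N,M)$ is finite. Since $H_{n-1}(N)\cong H^1(N)=0$, the group $H_{n-1}(N,M)$ injects into $H_{n-2}(M)$. The latter is torsion-free: it is zero if $q\geq 3$, a top homology group if $q=2$, and isomorphic to $H^1(M)$ if $q=1$. By (\ref{HR}), we conclude that $H^1(R)=0$ and that $H^2(R)$ is torsion-free.

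\subsubsection*{The ring $H^0(R)$}

Let $\Omega=\pi_0S$. The square (\ref{cart}) gives an exact sequence
$$
0\longrightarrow H^0(N)=\ZZ\longrightarrow H^0(R)\oplus H^0(D)\longrightarrow H^0(S)=\ZZ^\Omega\longrightarrow H^1(N)=0 .
$$
So $H^0(R)$ and $H^0(D)$ are subrings of $\ZZ^\Omega$ which span it and meet in the constants. Consequently $\ZZ^\Omega/H^0(R)\cong H^0(D)/\ZZ$ is torsion-free, that is,
$$
H^0(R)=(H^0(R)\otimes\mathbb Q)\cap\ZZ^\Omega .
$$
A unital subalgebra of $\mathbb Q^\Omega$ consists of the functions which are constant on the blocks of a partition. Hence $H^0(R)=\ZZ^I$ for a quotient $I$ of $\Omega$. If $q\geq 2$, then $H^0(D)=\ZZ^\Omega$ and $I$ is a point.

\subsubsection*{The pushout square}

The morphism $R\to C^*(S)\to\ZZ^\Omega$ satisfies the hypotheses of Lemma \ref{real}, the second arrow being the restriction to one point in each component. By (\ref{spec}), $X$ has simply connected components indexed by $I$, and $R\to C^*(X)$ is an equivalence. By (\ref{HR}), the homology of $X$ is finitely generated, so each component is equivalent to a finite complex.

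The square (\ref{cart}) is therefore obtained by applying $C^*$ to (\ref{sq}). Thus the map $X\cup_SD\to N$ is an isomorphism in cohomology. It is also an isomorphism in homology, since all the groups are finitely generated. It remains to check that $X\cup_SD$ is simply connected.

If $q\geq 2$, this follows from van Kampen's theorem, because $X$ is simply connected and $S\to D$ is bijective on $\pi_0$ and surjective on $\pi_1$. If $q=1$, then $X\cup_SD$ is a graph of spaces with simply connected vertex spaces. Its fundamental group is that of the graph, hence free, and its abelianization is $H_1(N)=0$. So this group is trivial and the graph is a tree. \qed

\subsection{The case of a genuine embedding}

\begin{pro}\label{genuine}
Let $x$ come from an embedding $e:E\to N$ such that the components of $N\setminus e(D)$ are simply connected. Then (\ref{H}) holds, and the natural map $N\setminus e(D)\to X$ is a weak equivalence.
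\end{pro}

\begin{proof}
By duality, $H^{n-1}(N,M)\cong H_1(N\setminus e(D))=0$, which is (\ref{H}). Here $X_K=|\cJ_K|\times(N\setminus e(D_K))$, so $N\setminus e(D)$ maps to $X$, under $E\setminus D$ and over $N$. Replacing $X$ by $N\setminus e(D)$ in (\ref{sq}) also gives a pushout. By Theorem \ref{compl} and the five lemma, our map is a homology equivalence. Both spaces have simply connected components, so it is a weak equivalence.
\end{proof}

\section{From complements to embeddings}\label{S4}

We now smooth the decomposition of Theorem \ref{compl}. The argument follows \cite{Br66} and \cite[Chapter 11]{Wall}. We give it in full because the codimension is small, $M$ need not be simply connected, and we also need a relative version.

\subsection{Simply connected surgery}

Let $L_m$ be $\ZZ$, $0$, $\ZZ/2$, $0$ for $m\equiv 0,1,2,3\pmod 4$. We use the following results, for which we refer to \cite[Chapter II]{Br72}, \cite[Chapter 10]{Wall} and \cite{KM}.
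\begin{itemize}
\item[(S1)] Let $(A,\partial A)$ satisfy Poincar\'e duality over $\ZZ$ in dimension $m$. Let $h:(W,\partial W)\to(A,\partial A)$ be a normal map of degree one which is a homology equivalence on the boundary. It has an obstruction $\sigma(h)\in L_m$, which vanishes if $h$ is a homology equivalence. The obstruction is invariant under normal bordism relative to the boundary, and it is additive under gluing along parts of the boundary over which the maps are homology equivalences. If $A$ is simply connected, $m\geq 5$ and $\sigma(h)=0$, then $h$ is normally bordant relative to the boundary to a homotopy equivalence.
\item[(S2)] For $m\geq 6$, every element of $L_m$ is the obstruction of a normal map $\Pi\to D^m$, where $\Pi$ is a plumbing whose boundary is a homotopy sphere in $bP_m$.
\item[(S3)] Let $h:Z'\to Z$ be a homotopy equivalence of compact simply connected manifolds of dimension $m\geq 5$, which is a diffeomorphism on the boundary and is normally bordant to the identity relative to the boundary. After a connected sum of $Z'$ with an element of $bP_{m+1}$, the map $h$ is homotopic to a diffeomorphism relative to the boundary.
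\end{itemize}

Let $x\in\cT(E)$ satisfy (\ref{H}). We replace $X$ by a finite complex containing $S$. We write $X_i$, $i\in I$, for its components, $S_i=S\cap X_i$, and
$$
g:N_x:=X\cup_SD\longrightarrow N
$$
for the homotopy equivalence of Theorem \ref{compl}. Let $\xi$ be the pullback by $g$ of the stable normal bundle $\nu_N$. The isomorphism $TE\cong f^*TN$ identifies $\xi$ over $D$ with the stable normal bundle of $D$.

\begin{lmm}\label{poincare}
Each pair $(X_i,S_i)$ satisfies Poincar\'e duality over $\ZZ$, with the fundamental class induced by that of $N_x\simeq N$.
\end{lmm}

\begin{proof}
Cap product with the fundamental class of $N_x$ gives a ladder of long exact sequences, commutative up to sign,
$$
\xymatrix@R=15pt@C=15pt{
\cdots\ar[r] & H^j(D,S)\ar[r]\ar[d] & H^j(N_x)\ar[r]\ar[d] & H^j(X)\ar[r]\ar[d] & \cdots\\
\cdots\ar[r] & H_{n-j}(D)\ar[r] & H_{n-j}(N_x)\ar[r] & H_{n-j}(X,S)\ar[r] & \cdots}
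$$
Since $\kappa_x[N]=[M]$, the image of this class in $H_n(D,S)$ is the fundamental class of $D$. So the first two vertical maps are isomorphisms, and so is the third.
\end{proof}

\subsection{Existence of embeddings}

\begin{thm}\label{exist}
Let $x$ be a $T_\infty$-embedding of $M$ in $N$ whose underlying map $f$ satisfies (\ref{H}). There is a manifold $M'$, with a degree one collapse map $M'\to M$, and an embedding $M'\to N$ which is homotopic to $M'\to M\to N$ and whose complement is homotopy equivalent to $X$. If $q\geq 2$, then $M'=M$ and the collapse map is the identity. If $q=1$, then $M'$ is obtained from $M$ by a connected sum of each component with an element of $bP_{d+1}$.
\end{thm}

\begin{proof}
By Lemma \ref{thick}, we may assume that $x\in\cT(E)$. Let $h:N\to N_x$ be a homotopy inverse of $g$. A homotopy $gh\simeq\mathrm{id}$ makes it a normal map to $(N_x,\xi)$. We make $h$ transverse to $M\subset D$, in such a way that $h^{-1}(D)$ is the pullback of $D$ to $M_0=h^{-1}(M)$. Then $M_0\to M$ is a normal map to $(M,\xi\oplus E)=(M,\nu_M)$. By the Pontryagin--Thom construction, its bordism class is $\kappa_x[N]\in\pi_0(M^{-TM})$. By Theorem \ref{collapse}, there is a normal bordism $B\to M$ from $M_0\to M$ to the identity of $M$.

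Let $D(B)$ and $S(B)$ be the pullbacks of $D$ and $S$ to $B$. We attach $D(B)$ to $N\times[0,1]$ along $h^{-1}(D)\times\{1\}$. This gives a normal bordism from $h$ to a normal map
$$
h_1:W\cup_SD\longrightarrow X\cup_SD,\qquad W=\big(N\setminus\mathrm{int}\,h^{-1}(D)\big)\cup S(B),
$$
which is the identity on $D$ and sends $W$ to $X$. Let $W_i$ be the preimage of $X_i$. By Lemma \ref{poincare}, the normal map $(W_i,S_i)\to(X_i,S_i)$ has an obstruction $\sigma_i\in L_n$. By (S1),
$$
\sum_{i\in I}\sigma_i=\sigma(h_1)=\sigma(h)=0 .
$$
If $q\geq 2$, there is only one $\sigma_i$, so it vanishes. If $n=5$, all of them vanish because $L_5=0$.

Suppose that $q=1$ and $n\geq 6$, so that $S(B)=B\times\{\pm1\}$. Let $M_a$ be a component of $M$, seen as an edge of the tree of Theorem \ref{compl}. For $\lambda\in L_n$, we can form the boundary connected sum of $B$ along $M_a$ with a plumbing of obstruction $\lambda$ given by (S2). This replaces $M_a$ by $M_a\#\Sigma$ with $\Sigma\in bP_n=bP_{d+1}$. The two copies of $B$ in $W$ have opposite orientations. So the obstruction changes by $\lambda$ at one end of the edge and by $-\lambda$ at the other end. Since the tree is connected and the sum of the $\sigma_i$ is zero, we can make all the $\sigma_i$ vanish in this way. Let $M'$ be the new end of $B$. In the other cases, let $M'=M$. We write $D'$ for the pullback of $D$ to $M'$.

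By (S1), surgeries in the interior of $W$ make each $W_i\to X_i$ a homotopy equivalence. The resulting normal map
$$
h_2:N_2=W\cup D'\longrightarrow N_x
$$
is a homology equivalence by the Mayer--Vietoris sequence. The manifold $N_2$ is simply connected by the van Kampen argument used for $N_x$. So $gh_2:N_2\to N$ is a homotopy equivalence, and it is normally bordant to $gh\simeq\mathrm{id}$. By (S3), it becomes homotopic to a diffeomorphism after a connected sum with a homotopy sphere, which we perform in the interior of $W$. The restriction of this diffeomorphism to $M'$ is the required embedding.
\end{proof}

\subsection{Isotopy of embeddings}

A diffeomorphism of $M$ supported in an oriented $d$-disc determines a twisted sphere of dimension $d+1$. We say that a diffeomorphism of $M$ is \emph{of type $bP$} if it is supported in one disc in each component, and if the corresponding twisted spheres lie in $bP_{d+2}$.

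\begin{thm}\label{unique}
Let $e_0,e_1:M\to N$ be embeddings whose complements have simply connected components, and assume that $\eta(e_0)$ and $\eta(e_1)$ are joined by a path. Then $e_0$ is isotopic to $e_1\circ\varphi$, where $\varphi$ is a diffeomorphism of type $bP$. If $q\geq 2$ or $bP_{d+2}=0$, one can take $\varphi=\mathrm{id}$.
\end{thm}

\begin{proof}
By Lemma \ref{thick}, we can extend $e_0$ and $e_1$ to embeddings $E\to N$, for the same bundle $E$, whose images in $\cT(E)$ are joined by a path $x_s$, $s\in[0,1]$. For $s=0,1$, let $W_s=N\setminus e_s(\mathrm{int}\,D)$. By Proposition \ref{genuine}, condition (\ref{H}) holds at $s=0$, hence for every $s$.

\emph{The normal map.} The squares (\ref{sq}) for the points $x_s$ form a family of pushouts over the contractible space $[0,1]$. So there is a single space $N_x=X\cup_SD$, with a family of homotopy equivalences $g_s:N_x\to N$ and of isomorphisms $g_s^*TN\cong TE$ over $D$. By Proposition \ref{genuine}, we may assume for $s=0,1$ that these data restrict on $D$ to $e_s$ and its derivative, and that $g_s$ restricts to a homotopy equivalence $X\to W_s$.

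For $s=0,1$, choose a homotopy inverse $h_s$ of $g_s$ which extends $e_s^{-1}$ and sends $W_s$ to $X$, with a homotopy $g_sh_s\simeq\mathrm{id}$ which is stationary on $e_s(D)$ and preserves $W_s$. The space of pairs formed by a homotopy inverse and such a homotopy is contractible, when no further condition is imposed. So these choices extend over $[0,1]$ and give a normal map
$$
H:N\times[0,1]\longrightarrow N_x\times[0,1].
$$
We make $H$ transverse to $M\times[0,1]$ relative to the boundary. The preimage $U_0$ comes with a normal map $U_0\to M\times[0,1]$ which is the identity on the boundary. Under the Pontryagin--Thom construction, it corresponds to the loop $s\mapsto\kappa_{x_s}[N]$ in $\Omega^\infty M^{-TM}$, based at $[M]$.

Theorem \ref{collapse} and the path from $\delta[N]$ to $1$ give paths from $\delta\kappa_{x_s}[N]$ to $1$, depending continuously on $s$. For $s=0$ and $s=1$, the second claim of that theorem and (D3) identify them with the preferred path from $\delta[M]$ to $1$. Since $\delta$ is an equivalence, the loop is null-homotopic. Hence $U_0\to M\times[0,1]$ is normally bordant to the identity relative to the boundary.

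\emph{Surgery.} We repeat the proof of Theorem \ref{exist} in dimension $n+1$, relative to $N\times\{0,1\}$. Attaching the disc bundle over the last bordism, we replace $H$ by a normal map
$$
\cW\cup(D\times[0,1])\longrightarrow N_x\times[0,1],\qquad \partial\cW=W_0\cup(S\times[0,1])\cup W_1 .
$$
The maps $\cW_i\to X_i\times[0,1]$ are homotopy equivalences on the boundary, and the sum of their obstructions in $L_{n+1}$ is zero. If $q\geq 2$, the only obstruction vanishes, and we set $U=M\times[0,1]$. If $q=1$, we kill the obstructions with plumbings as before. This replaces $M\times[0,1]$ by a manifold $U$, the connected sum of each of its components with an element of $bP_{n+1}=bP_{d+2}$.

After surgery in the interior, each $\cW_i\to X_i\times[0,1]$ is a homotopy equivalence. So $\cW_i$ is a simply connected $h$-cobordism from a component of $W_0$ to a component of $W_1$. Let $D(U)$ be the pullback of $D$ to $U$. As before, (S3) shows that, after a connected sum in the interior of $\cW$, there is a diffeomorphism
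\begin{equation}\label{cyl}
\cW\cup D(U)\cong N\times[0,1]
\end{equation}
which is the identity at both ends.

\emph{The isotopy.} There is a diffeomorphism $M\times[0,1]\to U$ which is the identity at $0$ and a diffeomorphism $\varphi$ of type $bP$ at $1$. Indeed, if $q\geq 2$ or $bP_{d+2}=0$, then $U\cong M\times[0,1]$ relative to the boundary and we take $\varphi=\mathrm{id}$. This covers $d=4$, because $bP_6=0$ \cite{KM}. In the remaining cases $d\geq 5$, and every homotopy $(d+1)$-sphere is a twisted sphere \cite{Smale}.

We get a product structure on $D(U)$, since $E$ is trivial when $q=1$. By the relative $h$-cobordism theorem \cite{Smale} in dimension $n+1\geq 6$, it extends over $\cW$. Composing with (\ref{cyl}), we obtain a pseudo-isotopy from the identity of $N$ to a diffeomorphism $\psi$ such that $\psi\circ e_0=e_1\circ\varphi$. Since $N$ is simply connected and $n\geq 5$, Cerf's theorem \cite{Cerf70} shows that $\psi$ is isotopic to the identity.
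\end{proof}

\section{Applications to hypersurfaces and to codimension two}\label{S5}

We end with the cases in which the hypotheses of Theorems \ref{exist} and \ref{unique} can be read off directly.

\begin{cor}\label{euclid}
Let $M$ be a closed connected manifold of dimension $d\geq 4$ with $H_1(M)=0$. If $T_\infty\Emb(M,\RR^{d+1})$ is non-empty, then $M\#\Sigma$ embeds in $\RR^{d+1}$ for some $\Sigma\in bP_{d+1}$, and $M$ has a locally flat topological embedding in $\RR^{d+1}$. If $bP_{d+1}=0$, for instance if $d$ is even, then $M$ embeds smoothly in $\RR^{d+1}$ if and only if $T_\infty\Emb(M,\RR^{d+1})$ is non-empty.
\end{cor}

\begin{proof}
The manifold $M$ is orientable and $H^{d-1}(M)\cong H_1(M)=0$. So every map $M\to S^{d+1}$ satisfies (\ref{H}), and Theorem \ref{exist} gives an embedding of $M\#\Sigma$ in $S^{d+1}$. It misses a point, and $M\#\Sigma$ is homeomorphic to $M$. Conversely, an embedding gives a $T_\infty$-embedding by (\ref{eta}).
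\end{proof}

Theorem \ref{exist} treats disconnected $M$ as well, so the same statement holds for links of such hypersurfaces, with one homotopy sphere for each component.

\begin{cor}\label{inj}
Let $M$ and $N$ be closed simply connected manifolds of dimensions $d\geq 4$ and $d+1$. Two embeddings of $M$ in $N$ with the same image in $\pi_0T_\infty\Emb(M,N)$ are isotopic up to a diffeomorphism of type $bP$. If $bP_{d+2}=0$, for instance if $d$ is odd or $d=4$, then $\pi_0\Emb(M,N)\to\pi_0T_\infty\Emb(M,N)$ is injective.
\end{cor}

\begin{proof}
An embedded copy of $M$ separates $N$. By van Kampen's theorem, the trivial group $\pi_1N$ is the free product of the fundamental groups of the two sides. So both sides are simply connected, and Theorem \ref{unique} applies.
\end{proof}

\begin{cor}
Let $N$ be a closed simply connected manifold of dimension $n\geq 5$, and let $M$ be a closed connected oriented manifold of dimension $n-2$. A map $f:M\to N$ such that $f_*[M]$ is primitive is homotopic to an embedding if and only if it underlies a $T_\infty$-embedding. In that case the embedding can be chosen with simply connected complement.
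\end{cor}

\begin{proof}
The group $H_{n-2}(N)\cong H^2(N)$ is torsion-free, so some class in $H^{n-2}(N)$ takes the value $1$ on $f_*[M]$. This is (\ref{H}), and we apply Theorems \ref{compl} and \ref{exist}.
\end{proof}

\begin{rmk}
Condition (\ref{H}) fails for null-homologous submanifolds of codimension two, such as knots, and for hypersurfaces of a sphere with $H_1(M)\neq 0$. The computation (\ref{HR}) remains valid there, but Lemma \ref{real} no longer applies, and we prove nothing further in these cases.
\end{rmk}

\end{document}
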